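\documentclass{article}
\usepackage{amsmath,amssymb}
\def\qed{\hfill$\square$}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Charts for branched projective structures and their stabilization by bubbling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that any two branched complex projective structures on a closed surface with the same holonomy become isomorphic after finitely many bubblings. This answers a question of Gallo, Kapovich and Marden for every holonomy representation. The proof adapts Kamada's method of stabilizing charts.
\end{abstract}

\section{Introduction}

Gallo, Kapovich and Marden \cite{GKM} proved that every non-elementary representation of a closed surface group in ${\rm PSL}_2(\mathbb C)$ is the holonomy of a projective structure with at most one branch point. Two surgeries, grafting and bubbling, change a structure without changing its holonomy. Problem~12.1.2 of \cite{GKM} asks whether these surgeries and their inverses connect any two branched projective structures with the same holonomy. Partial answers were given in \cite{Ba12, Ba17, CDF, Go, Ru19, Ru21} (see Remark~\ref{rem:history}). We give an affirmative answer in general, and show that grafting is not needed.

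The method comes from Kamada's stabilization of genus-two Lefschetz fibrations \cite{Kam11} (cf.\ \cite{Au03, Au05}). He describes a fibration by a labeled graph, called a chart, and adds basic charts, called nucleons. A nucleon is nomadic: it can be carried to any place in the chart. There it is used to complete an unwanted piece to a standard one, which can then be split off. Our nucleons are the branched self-coverings of the sphere. They are nomadic, and every piece of a projective structure over a disk can be completed to one of them.

\section{Branched projective structures}

Let $S$ be a closed, connected and oriented surface of genus $g\ge2$, and $\widetilde S$ its universal cover. Put $P=\mathbb{CP}^1$. A map from an oriented surface to $P$ is a {\it branched immersion} if near each point it is $z\mapsto z^m$ in some orientation-preserving topological coordinates. The {\it order} of the point is $m-1$, and a point of positive order is a {\it branch point}. For example, a continuous map which is an orientation-preserving embedding on each closed $2$-cell of a locally finite cell decomposition is a branched immersion.

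Let $\rho:\pi_1(S)\to{\rm PSL}_2(\mathbb C)$ be any homomorphism. A {\it branched projective structure} $\sigma$ with {\it holonomy} $\rho$, or simply a {\it structure}, is given by a $\rho$-equivariant branched immersion $D:\widetilde S\to P$, called its {\it developing map}. We identify $D$ with $D\circ\tilde h$, where $h$ is a homeomorphism of $S$ isotopic to the identity and $\tilde h$ is obtained by lifting the isotopy. For the equivalent definition by atlases, see \cite{CDF, Man}. We write $k(\sigma)$ for the sum of the orders of the branch points in $S$. A structure is {\it simple} if all its branch points have order one.

When we work on an arc or a disk in $S$, we choose a lift and regard $D$ as a map on the arc or disk. Any change made there is extended equivariantly. A path in $P$ is {\it polygonal} if it is a finite concatenation of embedded circular arcs, and a path in $S$ is {\it polygonal} if its development is. All arcs and boundaries of disks below are taken to be polygonal.

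\section{Main result}

An embedded arc $\alpha$ in $S$ is {\it admissible} if $D$ is injective on $\alpha$ and there is no branch point in the interior of $\alpha$.

\begin{definition}[cf.\ \cite{CDF, GKM}]{\rm
(1) Let $\alpha$ be admissible. Cut $S$ along $\alpha$ and $P$ along $D(\alpha)$, and glue the left bank of each cut to the right bank of the other. This inserts a disk, called a {\it bubble}, in $S$. The new surface is identified with $S$ by a homeomorphism which is the identity outside a disk around $\alpha$. The resulting structure $\sigma+\alpha$ is the {\it bubbling} of $\sigma$ along $\alpha$. It is {\it regular} if the ends of $\alpha$ are not branch points of $\sigma$. The inverse operation is a {\it debubbling}.

(2) Let $\Delta\subset S$ be a closed disk with no branch point on $\partial\Delta$, such that $D|_\Delta$ is a branched covering of a closed Jordan domain $U\subset P$. A {\it local replacement} replaces $D|_\Delta$ by another branched covering $\Delta\to U$ with the same restriction to $\partial\Delta$.
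}\end{definition}

Both operations preserve the holonomy. A bubbling raises the order of each end of $\alpha$ by one. A local replacement preserves $k(\sigma)$, and amounts to moving, splitting and merging branch points.

\begin{theorem}\label{thm:main}
Let $\sigma_1$ and $\sigma_2$ be branched projective structures on $S$ with the same holonomy $\rho$, and put $k_i=k(\sigma_i)$.
\begin{itemize}
\item[{\rm (1)}] The structures $\sigma_1$ and $\sigma_2$ are related by a finite sequence of bubblings and debubblings. If both are simple, regular ones suffice.
\item[{\rm (2)}] There is a structure which is obtained from each of $\sigma_1$ and $\sigma_2$ by bubblings alone.
\item[{\rm (3)}] If $k_1=k_2\ge 8g-5$, then $\sigma_1$ and $\sigma_2$ are related by local replacements alone.
\item[{\rm (4)}] The sequence in $(1)$ can be chosen so that each of its terms $\sigma$ satisfies
$$k(\sigma)\le\max\{k_1,\,k_2,\,8g-4\}+2.$$
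\end{itemize}
\end{theorem}

There is no assumption on $\rho$. It may be indiscrete, non-injective or elementary. A regular bubbling or debubbling never affects a branch point of order greater than one, so the last sentence of (1) needs its hypothesis.

\begin{remark}\label{rem:history}{\rm
For unbranched structures, graftings and their inverses are known to suffice when $\rho$ is quasi-Fuchsian (Goldman \cite{Go}), Schottky or generic (Baba \cite{Ba12, Ba17}).

For branched structures, the closest earlier work concerns quasi-Fuchsian $\rho$. In that case Calsamiglia, Deroin and Francaviglia \cite{CDF} proved that the space $\mathcal M_{k,\rho}$ of structures with $k(\sigma)=k$ is connected for $k>0$. This answers the question for such $\rho$ if moving branch points is admitted as a further operation. They also expressed a grafting as a bubbling followed by a debubbling. Ruffoni \cite{Ru19, Ru21} dispensed with moving branch points for quasi-Fuchsian structures which are unbranched, or generic with two branch points, and bounded the number of operations.

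We know of no earlier answer for arbitrary $\rho$, or for arbitrary branching. The assertion (3) says that $\mathcal M_{k,\rho}$ is connected for every $\rho$ when $k\ge8g-5$.
}\end{remark}

\section{Chart description}

We use charts for permutation monodromy (cf.\ \cite{CK, Kam07}). Permutations are multiplied from left to right.

\begin{definition}{\rm
Let $U$ be $P$ or a closed Jordan domain in $P$, and let $I$ be a finite set, whose elements are called {\it sheets}. A {\it chart} in $U$ is a finite graph each of whose edges has a normal orientation and is labeled with a permutation of $I$. An interior vertex is {\it black} if the product of the labels read around it is not the identity.
}\end{definition}

Cut $U$ along a chart and take one copy for each sheet. Across an edge labeled $s$, in the normal direction, join each sheet to its image under $s$. We obtain a branched covering of $U$ whose branch values are the black vertices.

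Conversely, consider a branched covering of a Jordan domain $U$, and number its sheets over a base point $q_0\in\partial U$. Take interior points $x_1,\dots,x_n$ which include all the branch values, and join $q_0$ to them by arcs which meet only at $q_0$ and leave $q_0$ in this order. The monodromies around the points form the {\it Hurwitz system} $(s_1,\dots,s_n)$, and the arcs with these labels form a chart of the covering. Two coverings $\Delta\to U$ which agree on $\partial\Delta$ and have the same Hurwitz system differ by a homeomorphism of $\Delta$ fixing $\partial\Delta$. Hence they define the same structure.

A {\it Hurwitz move} is the substitution $(a,b)\to(b,b^{-1}ab)$ on adjacent entries, or its inverse. It is realized by a change of the arcs which interchanges the order of two points and leaves the covering unchanged. It is also realized by keeping the arcs and moving the branch values along a braid. We use the following theorem, which goes back to Clebsch \cite{Cl} when the product is trivial.

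\begin{theorem}[Kluitmann \cite{Kl}]\label{thm:hurwitz}
Two tuples of transpositions which have the same length and the same product, and each of which generates the symmetric group on $d$ letters, are related by Hurwitz moves.
\end{theorem}

Suppose that $D|_\Delta$ covers $U$, and bubble along the lift to the sheet $i$ of an arc in $U$. This adds a new sheet $0$, which is capped off by $P\setminus U$, and the arc becomes an edge labeled $(0\,i)$. We call it a {\it free edge}. Suppose that the arc joins $x_j$ to $x_{j+1}$, running parallel to the two arcs from $q_0$, and that $x_{j+1}$ is not a branch value. Then the entries at $x_j$ and $x_{j+1}$ change by
\begin{equation}\label{eq:free}
(s,\ 1)\ \longrightarrow\ (s\cdot(0\,i),\ (0\,i)).
\end{equation}

\begin{lemma}\label{lem:split}
Suppose that $D|_\Delta:\Delta\to U$ is a covering of degree $m\ge2$ with a single branch point, lying over $z$. Let $z'\ne z$ be an interior point of $U$. A bubbling followed by a debubbling effects a local replacement whose result has a point of order $m-2$ over $z$, a point of order one over $z'$, and no other branching. If $m=2$, both operations are regular.
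\end{lemma}

{\it Proof.} Take a third interior point $u$. The Hurwitz system at $(z,z',u)$ is $(c,1,1)$ with $c=(1\,2\cdots m)$. Add a free edge labeled $(0\,1)$ from $z'$ to $u$, and put $c'=(0\,2\,3\cdots m)$. Three Hurwitz moves give
$$(c,(0\,1),(0\,1))\to((0\,1),c',(0\,1))\to(c',(1\,2),(0\,1))\to(c',(0\,2),(1\,2)),$$
and the points are now in the order $(z,u,z')$. We have $c'=c''\cdot(0\,2)$ with $c''=(2\,3\cdots m)$. By (\ref{eq:free}), the last system is obtained from $(c'',1,(1\,2))$ by adding a free edge from $z$ to $u$. Remove this free edge. Since $c''\cdot(1\,2)=c$, the covering of $\partial U$ is unchanged. The Riemann--Hurwitz formula shows that the new covering space is a disk. If $m=2$, then $c''=1$, so the second free edge is also a regular bubbling. \qed

\begin{lemma}\label{lem:replace}
A local replacement of $\sigma$ is a composition of bubblings and debubblings through structures with $k\le k(\sigma)+2$. If the two coverings have only branch points of order one, regular bubblings and debubblings suffice.
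\end{lemma}

{\it Proof.} Let $d$ be the common degree of the two coverings. Applying Lemma~\ref{lem:split} over small disks, we reduce the order of every branch point to one. The case $m=2$ then lets us move any branch value a short distance by regular operations. So we can make the $d-1$ branch values distinct, and move them along any path in the configuration space of ${\rm Int}\,U$. Thus we may assume that the two coverings have the same branch values.

Their Hurwitz systems consist of $d-1$ transpositions which generate the symmetric group. Both products are the monodromy along $\partial U$. By Theorem~\ref{thm:hurwitz}, a motion of the branch values along a braid turns one system into the other. \qed

\medskip
An admissible arc $\alpha$ has a {\it lens}. This is a closed disk $L\supset\alpha$ on which $D$ is injective, such that $\alpha\cap\partial L$ consists of the ends of $\alpha$. Put $U=D(L)$, and let $Q_2$ be the double covering of $P$ branched over the ends of $D(\alpha)$. Then $\sigma+\alpha$ is obtained by replacing $L$ with the complement in $Q_2$ of one lift of $P\setminus U$. The two lifts are interchanged by the deck transformation. Hence $\sigma+\alpha$ does not change when $\alpha$ is moved within a lens with its ends fixed.

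\begin{lemma}\label{lem:cut}
Let $\alpha_1$ and $\alpha_2$ be the two arcs obtained from an admissible arc $\alpha$ by deleting an open subarc whose closure lies in its interior. Then $\sigma+\alpha_1+\alpha_2$ is a bubbling of $\sigma+\alpha$.
\end{lemma}

{\it Proof.} Take a lens $L$ of $\alpha$ and put $U=D(L)$. Up to a homeomorphism of $P$, there are real numbers $a<u<v<b$ such that $D(\alpha)=[a,b]$, $D(\alpha_1)=[a,u]$ and $D(\alpha_2)=[v,b]$, and $U$ is convex.

Consider the chart in $P$ with sheets $0,1,2$ and two edges, $[a,u]$ labeled $(0\,1)$ and $[v,b]$ labeled $(0\,2)$. Its covering space $Q_3$ is a sphere. Let $E\subset Q_3$ be the closure of the part of the sheet $0$ lying over $P\setminus U$. Then $\sigma+\alpha_1+\alpha_2$ is obtained by replacing $L$ with $Q_3\setminus{\rm Int}\,E$.

Let $\gamma$ be the following embedded arc from $u$ to $v$. It first runs in $U$ above the real axis, and crosses the interval $(v,b)$ downward. It then leaves $U$, passes below $U$ and around $a$, and enters $U$ again from above. Finally it crosses $(a,u)$ downward, and runs in $U$ below the real axis to $v$.

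The two lifts of $\gamma$ which start at the branch point over $u$ lie successively in the sheets $\{0,1\}$, $\{2,1\}$ and $\{2,0\}$. So both end at the branch point over $v$, and together they form a Jordan curve. The curve misses $E$, since $\gamma$ is outside $U$ only while the sheets are $\{2,1\}$.

This curve divides $Q_3$ into two disks. Their degrees over $P\setminus\gamma$ are positive and add up to $3$. The disk of degree one is a bubble, whose interior is mapped homeomorphically onto $P\setminus\gamma$. The connected set $E$ contains a point over $\gamma$, so it lies in the other disk. Removing the bubble leaves a double covering of $P$ branched over $a$ and $b$, with $E$ as a lift of the closure of $P\setminus U$. This is the description of $\sigma+\alpha$ given above. \qed

\medskip
We write $\sigma\sim\sigma'$ if the two structures are related by a finite sequence of local replacements, regular bubblings and regular debubblings.

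\begin{theorem}\label{thm:chart}
If $\sigma_1$ and $\sigma_2$ have the same holonomy, then $\sigma_1\sim\sigma_2$.
\end{theorem}

\section{Proof of Theorem~\ref{thm:chart}}

\begin{definition}{\rm
A {\it nucleon} is an orientation-preserving branched covering $R:\Sigma\to P$, where $\Sigma$ is a sphere. Let $\alpha:[0,1]\to S$ and $\beta:[0,1]\to\Sigma$ be embedded arcs with $D\circ\alpha=R\circ\beta$. Cut along them, and glue the left bank of each cut to the right bank of the other. This inserts a disk in $S$ and defines a structure $\sigma\,\#_\alpha R$ with the same holonomy as $\sigma$.
}\end{definition}

Here the arcs may pass through branch points, and the path $D\circ\alpha$ need not be injective. The next lemma says that nucleons are nomadic in a strong sense: the class of the sum depends neither on the nucleon nor on where it is attached.

\begin{lemma}\label{lem:nomadic}
We have $\sigma\,\#_\alpha R\sim\sigma$.
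\end{lemma}

{\it Proof.} First we shorten the cut. For $0<t\le1$, let $\sigma^t$ be the sum along the restrictions of $\alpha$ and $\beta$ to $[0,t]$. Fix $t_0\in(0,1]$, and take a small round disk $U$ centered at $R(\beta(t_0))$. Let $\Delta_S\subset S$ and $\Delta_\Sigma\subset\Sigma$ be the disks around $\alpha(t_0)$ and $\beta(t_0)$ which cover $U$.

For $t$ near $t_0$, the cut enters each of these disks once through its boundary and ends in its interior. Hence the two cut disks are glued to a single disk in $\sigma^t$, which is a branched covering of $U$. Its boundary and its complement do not depend on $t$. So $\sigma^t$ and $\sigma^{t_0}$ differ by a local replacement. Since $(0,1]$ is connected, all the $\sigma^t$ are equivalent.

The same argument applies at the other end. Thus we may assume that $\alpha$ is admissible and free of branch points, and that $D(\alpha)$ lies in the interior of a round disk $U_0$ containing no branch value of $R$.

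Let $d$ be the degree of $R$. By local replacements over disks disjoint from $U_0$, we may assume that $R$ has $2d-2$ distinct branch values, each with a transposition as monodromy. Number the sheets over $U_0$ so that $\beta$ lies in the sheet $1$. By Theorem~\ref{thm:hurwitz}, there are arcs in the closure of $P\setminus U_0$ for which the Hurwitz system is
$$((1\,2),(1\,2),(1\,3),(1\,3),\dots,(1\,d),(1\,d)).$$
So $R$ has a chart consisting of $d-1$ disjoint free edges which miss $U_0$ and are labeled $(1\,2),\dots,(1\,d)$. Therefore $\sigma\,\#_\alpha R$ is obtained from $\sigma+\alpha$ by $d-1$ regular bubblings along arcs in the first bubble. \qed

\medskip
In the next lemma, a triangle with the wrong orientation is traded for its complement in the sphere. This device is due to Alexander \cite{Al}. For branched extensions of curves in general, see \cite{EM}.

\begin{lemma}\label{lem:fill}
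Let $\Delta$ be an oriented disk. Every closed polygonal path $c:\partial\Delta\to P$ extends to a map $\Delta\to P$ which is an orientation-preserving embedding on each triangle of a triangulation of $\Delta$.
\end{lemma}

{\it Proof.} Choose a coordinate in which $c$ misses $\infty$ and contains no vertical segment. Divide $c$ into at least three arcs $c_j$, each of which is a graph over an interval of the real axis. The arc $c_j$, the two upward vertical rays from its ends and the point $\infty$ form a Jordan curve $J_j$.

Regard $\Delta$ as the cone on $\partial\Delta$. Map the center to $\infty$, and the radii through the division points onto the corresponding rays. The boundary of the $j$-th sector is then mapped homeomorphically onto $J_j$. This map extends to an orientation-preserving homeomorphism of the sector onto one of the two closed domains bounded by $J_j$. \qed

\begin{lemma}\label{lem:exchange}
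If the developing maps of $\sigma$ and $\sigma'$ agree outside the interior of an embedded closed disk $\Delta\subset S$, then $\sigma\sim\sigma'$.
\end{lemma}

{\it Proof.} Let $O=S\setminus{\rm Int}\,\Delta$. Write $\Delta$ and $\Delta'$ for the disk equipped with the developing maps of $\sigma$ and $\sigma'$, respectively. Let $\Delta_0$ be a copy of the disk with the opposite orientation. Extend the common boundary path over $\Delta_0$ by Lemma~\ref{lem:fill}. We obtain two nucleons
$$R:\Delta\cup\Delta_0\to P,\qquad R':\Delta'\cup\Delta_0\to P.$$
Divide the boundary circle into two arcs $\alpha$ and $\beta$. We claim that
\begin{equation}\label{eq:exchange}
\sigma\,\#_\alpha R'=\sigma'\,\#_\beta R.
\end{equation}
Indeed, each side consists of the four pieces $O$, $\Delta$, $\Delta'$ and $\Delta_0$. On each side, $O$ is glued to $\Delta'$ and $\Delta_0$ to $\Delta$ along $\alpha$, while $O$ is glued to $\Delta$ and $\Delta_0$ to $\Delta'$ along $\beta$. The complement of $O$ is a disk, so the two identifications with $S$ are isotopic. This proves (\ref{eq:exchange}), and Lemma~\ref{lem:nomadic} gives $\sigma\sim\sigma'$. \qed

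\medskip
{\it Proof of Theorem~\ref{thm:chart}.} Fix a simplicial triangulation of $S$ with vertices $v_1,\dots,v_n$. After changing the developing map $D_i$ of $\sigma_i$ by an isotopy for $i=1,2$, we may assume that every edge is polygonal for both structures. For each edge $v_av_b$ with $a<b$, choose a lift $\tilde v_a\tilde v_b$ and a non-constant polygonal path in $P$ from $D_2(\tilde v_a)$ to $D_1(\tilde v_b)$.

We define equivariant maps $D^j:\widetilde S\to P$ for $j=0,\dots,n$ by induction. On the vertex $v_a$, let $D^j$ be $D_2$ if $a\le j$, and $D_1$ otherwise. On the edge $v_av_b$ with $a<b$, let $D^j$ be $D_1$ if $j<a$, the chosen path if $a\le j<b$, and $D_2$ if $b\le j$. Put $D^0=D_1$, and for $j\ge1$ extend $D^j$ over the triangles as follows.
\begin{itemize}
\item On a triangle not containing $v_j$, use $D^{j-1}$.
\item On a triangle whose vertex of largest index is $v_j$, use $D_2$.
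\item On any other triangle containing $v_j$, use Lemma~\ref{lem:fill}.
\end{itemize}
These choices agree with the values on the edges. After subdivision, $D^j$ is an orientation-preserving embedding on every triangle. Hence it is the developing map of a structure with holonomy $\rho$.

We have $D^n=D_2$. The maps $D^{j-1}$ and $D^j$ agree outside the interior of the closed star of $v_j$, which is an embedded disk. By Lemma~\ref{lem:exchange}, $\sigma_1\sim\sigma_2$. \qed

\section{Proof of Theorem~\ref{thm:main}}

{\it Proof of $(1)$.} The first sentence follows from Theorem~\ref{thm:chart} and Lemma~\ref{lem:replace}.

For the second, let a {\it resolution} of a structure be a simple structure obtained from it by local replacements in disjoint small disks around its branch points. Any two resolutions are related by local replacements between simple structures, as one sees by comparing both with a third one made in smaller disks.

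Suppose that two structures differ by a local replacement in $\Delta$, or by a regular bubbling along $\alpha$. Choose the small disks to miss $\partial\Delta$ or $\alpha$. Then we obtain resolutions which differ by an operation of the same kind. Thus, if $\sigma_1$ and $\sigma_2$ are simple, every term of the sequence in Theorem~\ref{thm:chart} may be taken to be simple, without changing the largest value of $k$. Now apply the second sentence of Lemma~\ref{lem:replace}. \qed

\medskip
{\it Proof of $(2)$.} We use the usual strip argument for the Church--Rosser property. Write $\tau\ge\sigma$ if $\tau$ is obtained from $\sigma$ by finitely many bubblings, possibly none. A {\it system} is a finite set $\mathcal A$ of admissible arcs, any two of which meet at most in common ends. Bubbling along one arc of a system leaves the others admissible, and the result $\sigma+\mathcal A$ of all the bubblings does not depend on their order.

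We claim that, if $\tau\ge\sigma$ and $\mathcal A$ is a system for $\sigma$, then there is a system $\mathcal A'$ for $\tau$ with
\begin{equation}\label{eq:strip}
\tau+\mathcal A'\ge\sigma+\mathcal A.
\end{equation}
By induction it is enough to treat $\tau=\sigma+\beta$. Move the arcs within lenses so that $\beta$ meets the arcs of $\mathcal A$ only in common ends and in finitely many transverse crossings of their interiors. Let $\mathcal A'$ be obtained from $\mathcal A$ by deleting a short open subarc around each crossing. Repeated use of Lemma~\ref{lem:cut} gives $\sigma+\mathcal A'\ge\sigma+\mathcal A$. Since $\mathcal A'\cup\{\beta\}$ is a system, we have $\tau+\mathcal A'=(\sigma+\mathcal A')+\beta$. This proves (\ref{eq:strip}).

Now follow the sequence from $\sigma_1$ to $\sigma_2$ given by (1). Suppose that $\tau\ge\sigma_1$ and $\tau\ge\sigma$ for a term $\sigma$, and let $\sigma'$ be the next term. If $\sigma'$ is a debubbling of $\sigma$, then $\tau\ge\sigma'$. If $\sigma'=\sigma+\alpha$, then (\ref{eq:strip}) with $\mathcal A=\{\alpha\}$ gives $\tau'\ge\tau$ with $\tau'\ge\sigma'$. The assertion follows by induction. \qed

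\medskip
For (3) we regard developing maps as sections of the flat $P$-bundle $Y\to S$ with holonomy $\rho$, as in \cite{GKM}. The following lemma is a form of the local description of $\mathcal M_{k,\rho}$ in \cite{CDF}.

\begin{lemma}\label{lem:close}
Let $D$ be a smooth developing map which is a local diffeomorphism away from its branch points. Any smooth developing map $D'$ with the same holonomy which is sufficiently $C^1$-close to $D$, as a section of $Y$, is obtained from $D$ by an isotopy and local replacements.
\end{lemma}

{\it Proof.} Take disjoint small disks $\Delta_j$ around the branch points of $D$ which cover round disks $U_j$. By the inverse function theorem, there is an embedding $h$ of $S\setminus\bigcup{\rm Int}\,\Delta_j$ in $S$, close to the inclusion, with $D'\circ h=D$. It is well defined on $S$ because it is locally unique. Extend it to a homeomorphism $h$ of $S$ close to the identity.

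The branched immersion $D'\circ h$ agrees with $D$ on $\partial\Delta_j$, and maps $\Delta_j$ into a small neighborhood of $U_j$. Its degree on $\Delta_j$ over $P\setminus U_j$ is constant, and hence zero. Since it is an open map, it is a branched covering $\Delta_j\to U_j$. \qed

\medskip
{\it Proof of $(3)$.} Put $k=k_1=k_2$ and $e=k-2g+2$, so that $e\ge6g-3$. Give $S$ a complex structure $J$, with canonical bundle $K$. Then $Y$ is the projectivization of a holomorphic vector bundle $E$ of rank two. The holomorphic sections of $Y$ are the $\rho$-equivariant holomorphic maps $\widetilde S\to P$. They correspond to the line subbundles $M\subset E$, and the normal bundle $N$ of the section has degree $\deg E-2\deg M$.

For a constant map, $N$ is flat and $\deg N=0$. For a non-constant map, the derivative is a non-zero section of $K\otimes N$, so the total branching order is $2g-2+\deg N$. In particular $\deg N\ge2-2g$ for every holomorphic section. Moreover, the sections with $\deg N=e$ are exactly the holomorphic developing maps with total branching order $k$. Let $\mathcal S(J)$ be the set of these sections.

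Let $L$ be a line bundle with $\deg E+2\deg L\ge6g-5$. We claim that $H^1(E\otimes L)=0$. Otherwise Serre duality gives a non-zero map $E\to K\otimes L^{-1}$. Its kernel $M$ is a line subbundle with $\deg(E/M)\le2g-2-\deg L$. For the corresponding section,
$$\deg N=2\deg(E/M)-\deg E\le4g-4-(6g-5)<2-2g,$$
which is impossible.

The parity of $\deg E$ is a topological invariant of $Y$, and it equals that of $e$. So $\ell=(e-\deg E)/2$ is an integer. For $L\in{\rm Pic}^\ell(S,J)$ and any point $x$, the claim applies to both $L$ and $L(-x)$. Thus the spaces $H^0(E\otimes L)$ form a vector bundle over ${\rm Pic}^\ell(S,J)$, and each $E\otimes L$ is globally generated. Since its rank is two, a general section of $E\otimes L$ vanishes nowhere.

It follows that $\mathcal S(J)$ is parametrized by a non-empty Zariski open subset of a projective bundle over ${\rm Pic}^\ell(S,J)$. This set is connected. By Lemma~\ref{lem:close}, the elements of $\mathcal S(J)$ belong to a single class $\kappa(J)$ under local replacements.

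After isotopies, we may assume that $D_i\in\mathcal S(J_i)$ for smooth complex structures $J_1$ and $J_2$. Join these by a smooth path $J_t$. For a section in $\mathcal S(J_{t_0})$, the linearization of the Cauchy--Riemann equation is the operator $\bar\partial$ of $N$. It is surjective, since $\deg N=e>2g-2$. By the implicit function theorem, the section deforms, continuously in the $C^1$-topology, to sections in $\mathcal S(J_t)$ for $t$ near $t_0$. By Lemma~\ref{lem:close}, $\kappa(J_t)$ is locally constant. Hence $\kappa(J_1)=\kappa(J_2)$. \qed

\medskip
{\it Proof of $(4)$.} By (1), $k_1\equiv k_2\pmod2$. Let $k$ be the least integer of this parity with $k\ge\max\{k_1,k_2,8g-5\}$. Then $k\le\max\{k_1,k_2,8g-4\}$. Apply regular bubblings along short arcs to $\sigma_1$ and $\sigma_2$ until both have total branching order $k$. By (3), the results are related by local replacements. Lemma~\ref{lem:replace} realizes these through structures of total branching order at most $k+2$. If $\sigma_1$ and $\sigma_2$ are simple, we first pass to resolutions, as in the proof of (1). \qed

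\section{Concluding remark}

The bound in the assertion (3) of Theorem~\ref{thm:main} must grow at least linearly with $g$. Let $\rho$ be trivial and $g\ge3$. The structures with $k=2g+2$ are the double branched coverings $S\to P$, and a local replacement does not change the isotopy class of the covering involution. A hyperelliptic involution is not central in the mapping class group when $g\ge3$. So these structures are not all related by local replacements. We do not know the best bound.

Complex analysis was used only for (3) and (4). The proofs of (1) and (2) are topological, and they give no bound on the number of bubblings in terms of $g$, $k_1$ and $k_2$. Also, our sequences pass through branched structures even when $\sigma_1$ and $\sigma_2$ are unbranched. They therefore do not settle the separate question in \cite{GKM} of whether unbranched structures with the same holonomy are always related by graftings and their inverses.

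\end{document}
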